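\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sbb}{\mathbb{S}}
\newcommand{\Tbb}{\mathbb{T}}
\newcommand{\Dbb}{\mathbb{D}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rico}{\mathring{\mathrm{Ric}}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\scal}{\mathrm{R}}
\newcommand{\Vol}{\operatorname{Vol}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{kor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{bem}[thm]{Remark}

\begin{document}
\begin{center}
{\LARGE The almost-Schur lemma without curvature assumptions and a converse to the Hitchin--Thorpe inequality\par}
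\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.4cm}

\begin{abstract}
De\,Lellis and Topping asked whether, in dimensions three and four, their almost-Schur inequality holds for all metrics with a constant depending only on the topology. We show that it fails on every closed three-manifold, and that for a closed, simply connected four-manifold such a constant exists if and only if $2\chi\le 3|\tau|$. The main step is an approximate converse to the Hitchin--Thorpe inequality. Every closed, simply connected four-manifold with $2\chi>3|\tau|$ is homeomorphic to a manifold carrying metrics with uniformly bounded Ricci curvature and volume bounded away from zero which satisfy $\Ric=-g$ outside a set of arbitrarily small volume. These metrics are assembled from Einstein manifolds of finite volume, collapsed circle bundles and gravitational instantons.
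\end{abstract}

\section{Introduction}
By Schur's lemma, a connected Riemannian manifold of dimension $n\ge3$ whose trace-free Ricci tensor $\Rico$ vanishes has constant scalar curvature $\scal$. De\,Lellis--Topping \cite{DT}, and independently Andrews, made this quantitative. If $(M,g)$ is closed with $\Ric\ge0$, and $\overline{\scal}$ is the mean value of $\scal$, then
\begin{align}\label{eq_AS}
\int_M(\scal-\overline{\scal})^2\le C\int_M|\Rico|^2
\end{align}
with $C=\frac{4n(n-1)}{(n-2)^2}$. This \emph{almost-Schur lemma} is the intrinsic relative of the estimate of De\,Lellis--M\"uller \cite{DM} for nearly umbilical surfaces in $\R^3$. Wolff \cite{wolff} showed that the two points of view meet on the Minkowski lightcone. In dimension at least three, his De\,Lellis--M\"uller type estimate for cross sections is \eqref{eq_AS} for conformally round metrics.

The theorem of De\,Lellis--M\"uller has no curvature hypothesis. Both \cite{DT} and \cite{wolff} assume a sign, and both ask what survives without it. De\,Lellis--Topping disproved \eqref{eq_AS} for every $C$ on $\Sbb^n$ with $n\ge5$, where small necks cost little for scaling reasons, and on three-manifolds whose topology depends on $C$. They left open whether \eqref{eq_AS} holds for $n=3$ and $n=4$ with a constant depending on the topology of $M$. In these dimensions Ge--Wang \cite{GW1,GW2} relaxed the hypothesis to $\scal\ge0$ and repeated the question. Cheng \cite{cheng} obtained a constant depending on a lower Ricci bound and the first eigenvalue of the Laplacian, and K\"onig--Peteranderl \cite{KP} refined the inequality in the conformal class of $\Sbb^3$.

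We answer the question of De\,Lellis--Topping in Theorem \ref{thm_schur}. No closed three-manifold admits a constant as in \eqref{eq_AS}, and neither does $\Sbb^4$. For a closed, simply connected four-manifold with Euler characteristic $\chi$ and signature $\tau$ there is an exact threshold:
\[
\text{\eqref{eq_AS} holds with a topological constant}\quad\Longleftrightarrow\quad 2\chi\le3|\tau|.
\]
In that case the best constant is $12$, as in \cite{DT}. The counterexamples have bounded Ricci curvature and bounded volume. They also rule out the $L^p$-version of \eqref{eq_AS} for every finite $p$, on these manifolds and on all spheres $\Sbb^n$, $n\ge3$.

The implication from right to left is immediate from the Gauss--Bonnet and signature formulas. The same formulas give the Hitchin--Thorpe inequality \cite{hitchin,thorpe}, according to which an Einstein four-manifold with $\scal\ne0$ has $2\chi>3|\tau|$. The other implication rests on a converse to this inequality, Theorem \ref{thm_main}. A closed, simply connected four-manifold satisfies $2\chi>3|\tau|$ if and only if it is homeomorphic to a manifold with metrics $g_j$ such that
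\begin{align}\label{eq_AE}
\sup_j\|\Ric_{g_j}\|_{L^\infty}<\infty,\qquad \Vol(g_j)\to v,\qquad \Vol\{\Ric_{g_j}\ne-g_j\}\to0
\end{align}
for some $v>0$. In particular $\Ric_{g_j}+g_j\to0$ in $L^p$ for all $p<\infty$. One has to allow a homeomorphism here because of LeBrun's Seiberg--Witten estimates \cite{lebrun1}, see Proposition \ref{prop_exotic}. For all but finitely many homeomorphism types, however, we obtain the standard smooth structure.

Exact Einstein metrics are known on many of these manifolds, mostly from K\"ahler geometry \cite{besse}; see also \cite{chustern} for connected sums of $\Sbb^2\times\Sbb^2$. For large families with $2\chi\le3|\tau|$, LeBrun \cite{lebrun2} computed the infimum of $\int|\Rico|^2$. We know of no earlier construction that covers the whole range $2\chi>3|\tau|$, or that gives metrics with small $\int|\Rico|^2$ on a manifold homeomorphic to $2\CP^2$ or $3\CP^2$.

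The proof has two steps. First, we glue Einstein manifolds of finite volume along hypersurfaces on which a circle has collapsed. This yields a connected sum operation under which $\chi$ and $\tau$ are both additive, so that nothing is lost in the Hitchin--Thorpe inequality. It reduces the problem to the homeomorphism types of $k\CP^2$ for $k=0,1,2,3$. For $k=0$ we use Ivan\v si\'c's hyperbolic link in $\Sbb^4$. Second, we construct the other three manifolds from the K\"ahler--Einstein metrics on the complement of four lines in $\CP^2$, on the product of two thrice-punctured spheres, and on a ball quotient of Hirzebruch. Their ends are closed up with $k+1$ Taub--NUT metrics. A long flat cylinder, inserted into one of the collapsed necks, then violates \eqref{eq_AS}.

Several ingredients are borrowed. Collapse along tori is due to Cheeger--Gromov \cite{CG}. Anderson glued Schwarzschild metrics into collapsed circles \cite{anderson1} and studied Einstein metrics on Dehn fillings \cite{anderson2}. Taub--NUT metrics are used to change the degree of a collapsed circle bundle in \cite{foscolo,HSVZ}, and Proposition \ref{prop_kummer} is the Kummer construction in the form used in \cite{lebrun2}. Gluing complements of line arrangements along circle bundles comes from Mikhalkin \cite{mikhalkin} and Golla--Martelli \cite{GM}. Killing fundamental groups by torus surgery is a standard device, cf.\ \cite{FPS}.

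Section \ref{sec_prelim} collects the known results that we use. Section \ref{sec_blocks} develops the gluing, and Section \ref{sec_positive} supplies the Einstein pieces. The three definite manifolds are built in Section \ref{sec_definite}. The main theorems are proved in Section \ref{sec_main}, and Section \ref{sec_comments} contains some comments.

\section{Preliminaries}\label{sec_prelim}
\subsection{General setup}
All manifolds are smooth, and closed manifolds are connected. We write $\Tbb^k=\R^k/2\pi\Z^k$, $\Dbb^k$ for the closed unit disc, and $\d\Omega^2$ for the round metric on a unit sphere. A circle action on $\Tbb^k$ is \emph{linear} if it is the translation action of a circle subgroup. Pull-backs along bundle projections are suppressed.

On a closed, oriented Riemannian four-manifold, with $W^\pm$ regarded as endomorphisms of $\Lambda^\pm$, one has \cite[Chapter 6]{besse}
\begin{align}\label{eq_GB}
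4\pi^2(2\chi\pm3\tau)=\int_M2|W^\pm|^2+\frac{\scal^2}{24}-\frac12|\Rico|^2,
\end{align}
and therefore
\begin{align}\label{eq_HT}
\int_M\scal^2\le12\int_M|\Rico|^2+96\pi^2(2\chi-3|\tau|).
\end{align}

By Freedman's theorem \cite{freedman}, closed, simply connected smooth four-manifolds with isomorphic intersection forms are homeomorphic. By Wall's theorem \cite{wall}, they become diffeomorphic after connected sum with sufficiently many copies of $\Sbb^2\times\Sbb^2$. Indefinite unimodular forms are determined by rank, signature and parity, and definite ones of rank at most four are diagonal. If the intersection form of such a manifold is even, then $16$ divides $\tau$ by Rokhlin's theorem. See \cite[Chapter 1]{GS}.

\subsection{Shrinking torus fibres}
The following observation goes back to \cite{CG}.

\begin{lem}\label{lem_shrink}
Let $U\to B$ be a $\Tbb^k$-bundle whose transition maps are affine on the fibres, and let $b$ be a metric on $B$. Let $q\ge0$ be a symmetric $2$-tensor on $U$ which is positive definite on the fibres and invariant under fibre translations in every bundle chart. Then, over any compact subset of $B$, the metrics $b+\lambda^2q$, $0<\lambda\le1$, have uniformly bounded curvature and volume $O(\lambda^k)$.

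Suppose that $U$ is a principal circle bundle and $q=f^2\eta^2$, with $\eta$ a connection form and $f>0$ a function on $B$. Then, as $\lambda\to0$, $|\Ric|$ converges locally uniformly to the corresponding function for the warped product $b+f^2\d y^2$.
\end{lem}
\begin{proof}
In a bundle chart $(x,\theta)$ put $y=\lambda\theta$. The metric becomes
\[
b+q_{ij}(x)\,\d y^i\d y^j+2\lambda q_{ia}(x)\,\d y^i\d x^a+\lambda^2q_{ab}(x)\,\d x^a\d x^b,
\]
which converges smoothly to the metric $b+q_{ij}(x)\,\d y^i\d y^j$.
\end{proof}

\subsection{Einstein metrics of finite volume}
A \emph{Dehn filling} attaches $\Tbb^{n-2}\times\Dbb^2$ to a boundary component $\Tbb^{n-1}$ by a linear map. Any primitive class in $\pi_1(\Tbb^{n-1})$ can be killed in this way. For $n\le4$ linearity is no restriction, as every diffeomorphism of $\Tbb^{n-1}$ is isotopic to a linear one.

\begin{thm}\label{thm_known}\leavevmode
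\begin{enumerate}
\item[\emph{(i)}] \emph{(Myers \cite{myers}, with Thurston's hyperbolization theorem.)} Every closed three-manifold is a Dehn filling of a complete hyperbolic manifold of finite volume with one cusp, whose section is a torus.
\item[\emph{(ii)}] \emph{(Ivan\v si\'c \cite{iv1,iv2}, see also \cite[Theorem 1]{martelli}.)} The standard $\Sbb^4$ is a Dehn filling of a complete hyperbolic manifold of finite volume with five cusps, whose sections are three-tori.
\item[\emph{(iii)}] \emph{(Hirzebruch \cite{hirzebruch}, see also \cite{DS}.)} Let $\zeta=e^{\pi i/3}$ and $E=\C/\Z[\zeta]$. Blow up $E\times E$ at the origin and remove the strict transforms of the four curves
\[
\{w=0\},\quad\{z=0\},\quad\{w=z\},\quad\{w=\zeta z\}.
\]
The result is a complete complex hyperbolic surface of finite volume, and the blow-up is its smooth toroidal compactification.
\end{enumerate}
\end{thm}

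For a complex coordinate $z$ near $0$ put $t=\log\log\frac1{|z|}$ and $\theta=\arg z$. The Poincar\'e metric of the punctured disc is $\d t^2+e^{-2t}\d\theta^2$. Consider a holomorphic chart of a surface in which a divisor $D$ is $\{z_1=0\}$ or $\{z_1z_2=0\}$. The \emph{local model} in this chart is, respectively,
\[
\d t_1^2+e^{-2t_1}\d\theta_1^2+|\d z_2|^2\qquad\text{or}\qquad \d t_1^2+e^{-2t_1}\d\theta_1^2+\d t_2^2+e^{-2t_2}\d\theta_2^2 .
\]
A metric on the complement of $D$ has \emph{Poincar\'e type} if, near every point of $D$, it is uniformly equivalent to the local model and its covariant derivatives of each order with respect to that model are bounded.

\begin{thm}[R.~Kobayashi \cite{kobayashi}, see also \cite{TY}]\label{thm_KE}
Let $X$ be a smooth projective surface and $D$ a divisor with simple normal crossings such that $K_X+D$ is ample. Then $X\setminus D$ carries a K\"ahler metric $g_{KE}$ of Poincar\'e type with $\Ric=-g_{KE}$. In particular, it is complete and has finite volume.
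\end{thm}

\section{Almost Einstein blocks}\label{sec_blocks}
In this section $n\ge3$.

\begin{defi}\label{defi_block}
A \emph{block} is a compact $n$-manifold $N$, possibly disconnected, with a free circle action on $\partial N$. A metric on $N\cup([0,\infty)\times\partial N)$ is \emph{adapted} if on each end $[0,\infty)\times Y$ it has, for large $t$, the form
\begin{align}\label{eq_end}
\d t^2+h+c^2e^{-2t}\eta^2 .
\end{align}
Here $h$ is a metric on $Y/\Sbb^1$, $\eta$ is a connection form on $Y$, and $c>0$.

The block is \emph{almost Einstein with volume $v\ge0$} if there is a constant $\Lambda>0$ such that for every $\varepsilon>0$ some adapted metric $g$ satisfies
\[
|\Ric|\le\Lambda,\qquad|\Vol(g)-v|<\varepsilon,\qquad\Vol\{\Ric\ne-g\}<\varepsilon .
\]
If $v=0$, we call the block \emph{thin}.
\end{defi}

\begin{bem}\label{bem_block}
The data $h,\eta,c$ may depend on $\varepsilon$. Inverting the action on a boundary component changes nothing, so ``equivariant'' will mean equivariant up to inversion. Applying Lemma \ref{lem_shrink} to unit intervals in $t$, we see that \eqref{eq_end} satisfies $|\Ric|^2\to|\Ric_h|^2+2$ as $ce^{-t}\to0$. In particular, $|\Ric|\le\Lambda$ implies $|\Ric_h|\le\Lambda$.
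\end{bem}

\subsection{Gluing}
A finite disjoint union of almost Einstein blocks is almost Einstein, and the volumes add.

\begin{lem}\label{lem_glue}
Let $N$ be almost Einstein with volume $v$. If two boundary components are identified by an equivariant diffeomorphism, the resulting block is almost Einstein with volume $v$.
\end{lem}
\begin{proof}
Let $Y$ be the common boundary component. Fix a metric as in Definition \ref{defi_block}, with data $h_\pm,\eta_\pm,c_\pm$ on the two ends. Choose $A\ge1$ so large that all convex combinations of $Ah_-$ and $Ah_+$ have $|\Ric|\le\Lambda$. Scaling up, interpolating and scaling down gives a path from $h_-$ to $h_+$ through metrics with $|\Ric|\le\Lambda$. We traverse it smoothly and sufficiently slowly. This gives metrics $h_s$, $s\in[0,L]$, equal to $h_-$ on $[0,1]$ and to $h_+$ on $[L-1,L]$, such that $b=\d s^2+h_s$ has $|\Ric_b|\le\Lambda+1$.

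Fix once and for all a smooth $F>0$ with $F(s)=e^{-s}$ near $0$ and $F=1$ on $[1,\infty)$, and put $f(s)=F(s)F(L-s)$. The function $f$ varies only where $h_s$ is constant. Hence $b+f^2\d y^2$ has $|\Ric|\le\Lambda+C$ with a universal $C$. Let $\eta$ be a connection form on $[0,L]\times Y$ which equals $\eta_\pm$ near the two boundary components.

For small $\lambda$, cut off the two ends where $c_\pm e^{-t}=\lambda$, and join them by the neck
\begin{align}\label{eq_neck}
\big([0,L]\times Y,\ b+\lambda^2f^2\eta^2\big).
\end{align}
The resulting metric is smooth. By Lemma \ref{lem_shrink}, for $\lambda$ small enough the neck has $|\Ric|\le\Lambda+C+1$. The volumes of the neck and of the discarded ends tend to zero with $\lambda$.
\end{proof}

\begin{lem}\label{lem_thin}
The following blocks are thin:
\begin{enumerate}
\item[\emph{(i)}] a principal circle bundle over a compact $(n-1)$-manifold;
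\item[\emph{(ii)}] $[0,1]\times\Tbb^{n-1}$, with any two linear actions on the two boundary components;
\item[\emph{(iii)}] a compact four-manifold with a circle action which is free apart from finitely many interior fixed points;
\item[\emph{(iv)}] $\Sbb^{n-2}\times\Dbb^2$ for $n\ge4$, with the action that rotates $\Dbb^2$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Fix an adapted metric of the form $b+f^2\eta^2$ and consider $b+\lambda^2f^2\eta^2$. Lemma \ref{lem_shrink} and Remark \ref{bem_block} give the claim as $\lambda\to0$.

(ii) Fix an adapted metric $\d t^2+q_t$ on $\R\times\Tbb^{n-1}$ with each $q_t$ translation invariant. The metrics $\d t^2+\lambda^2q_t$ are adapted, are locally isometric to it, and have volume $O(\lambda^{n-1})$.

(iii), (iv) Near an isolated fixed point, the action in (iii) is the Hopf action on $\Dbb^4$ in suitable coordinates. By (i) and Lemma \ref{lem_glue}, it suffices to treat this block. The Taub--NUT metric on $\R^4$ and the Riemannian Schwarzschild metric on $\Sbb^{n-2}\times\R^2$ are
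\begin{align*}
&V(\d r^2+r^2\d\Omega^2)+\lambda^2V^{-1}\eta^2,&& V=1+\frac{\lambda}{2r},\\
&V^{-1}\d r^2+r^2\d\Omega^2+\lambda^2V\eta^2,&& V=1-\Big(\frac{(n-3)\lambda}{2r}\Big)^{n-3}.
\end{align*}
Here $\eta$ is the standard connection form of the Hopf bundle in the first line, and $\eta=\d\theta$ in the second. Both metrics are smooth and Ricci-flat, and $\{r\le2\}$ has volume $O(\lambda)$.

Multiply $V-1$ by a fixed cut-off function which equals $1$ for $r\le1$ and $0$ near $r=2$. For $r\ge2$ continue by $\d r^2+a(r)^2\d\Omega^2+\lambda^2f(r)^2\eta^2$, where $(a,f)=(r,1)$ near $r=2$ and $(a,f)=(1,e^{-r})$ for $r\ge3$. Since $V\to1$ smoothly on $[1,2]$, the proof of Lemma \ref{lem_shrink} and Remark \ref{bem_block} bound the curvature on $\{r\ge1\}$ uniformly. The total volume is $O(\lambda)$.
\end{proof}

\begin{defi}
A closed manifold is \emph{decomposable with volume $v$} if it is obtained from an almost Einstein block with volume $v$ and non-empty boundary by gluing the boundary components equivariantly in pairs.
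\end{defi}

By Lemma \ref{lem_glue}, such a manifold carries metrics satisfying \eqref{eq_AE}.

\begin{kor}\label{kor_dehn}
Let $N$ be a connected almost Einstein block with volume $v$ whose boundary is a non-empty union of tori with linear actions. Then every closed manifold obtained from $N$ by Dehn filling is decomposable with volume $v$.
\end{kor}
\begin{proof}
Let the circle act on the first factor of each $\Tbb^{n-2}\times\Dbb^2$. This block is thin by Lemma \ref{lem_thin} (i). Attach it to $N$ through a block of type (ii).
\end{proof}

\subsection{Connected sums}
\begin{lem}\label{lem_drill}
Let $M$ be decomposable with volume $v$.
\begin{enumerate}
\item[\emph{(i)}] The decomposition can be chosen so that one of the gluing hypersurfaces is $\Tbb^{n-1}$ with a linear action.
\item[\emph{(ii)}] The block $M\#(\Sbb^{n-2}\times\Dbb^2)$, with the boundary action that rotates $\partial\Dbb^2$, is almost Einstein with volume $v$.
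\end{enumerate}
\end{lem}
\begin{proof}
Thicken one gluing hypersurface $Y$ to the principal circle bundle $[0,1]\times Y$. Embed $\Tbb^{n-3}\times\Dbb^2$ into a ball in the interior of its base. The preimage is $U=\Tbb^{n-2}\times\Dbb^2$, with the circle acting on the first factor. By Lemmas \ref{lem_glue} and \ref{lem_thin} (i), $U$ is thin and $M\setminus\operatorname{int}U$ is almost Einstein with volume $v$. This proves (i).

Now choose a concentric annulus $A$ in the interior of $\Dbb^2$, and let the circle act on $\Tbb^{n-2}\times A$ by rotating $A$. On both sides of this region, use blocks of type (ii) to return to the original action. Remove an invariant open tubular neighbourhood of one orbit in the interior of $\Tbb^{n-2}\times A$. What remains of $U$ is a union of thin blocks, so what remains of $M$ is almost Einstein with volume $v$.

The removed set lies in a ball $\Dbb^{n-2}\times\Dbb^2\subset U$, in which the action on it is the standard rotation. Removing such a set from $\Sbb^n$ leaves $\Sbb^{n-2}\times\Dbb^2$, equivariantly. Hence the remaining block is the one in (ii).
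\end{proof}

\begin{prop}\label{prop_sum}
Let $M,M'$ be oriented four-manifolds which are decomposable with volumes $v,v'$. Then
\[
M*M':=M\#M'\#(\Sbb^2\times\Sbb^2)
\]
is decomposable with volume $v+v'$, and $M\#\CP^2\#\CPb^2$ is decomposable with volume $v$.
\end{prop}
\begin{proof}
For the first claim, glue the two blocks of Lemma \ref{lem_drill} (ii). A reflection of $\Sbb^2$ is equivariant, so the orientations can be matched.

For the second, consider the action $[e^{i\theta}z_0:z_1:z_2]$ on $\CP^2$. It fixes a point and a line and is free elsewhere. Form $\CP^2\#\CPb^2$ equivariantly at points of the fixed lines. The fixed set now consists of two points and a sphere of self-intersection zero. The complement of an invariant neighbourhood $\Sbb^2\times\Dbb^2$ of this sphere is thin by Lemma \ref{lem_thin} (iii). Glue it to $M\#(\Sbb^2\times\Dbb^2)$.
\end{proof}

We also need two manifolds on the line $2\chi=3|\tau|$.

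\begin{prop}\label{prop_kummer}
The K3 surface is decomposable with volume $0$. So is a manifold $M_4$ homeomorphic to $4\CP^2$.
\end{prop}
\begin{proof}
Let $B=\Tbb^3$ with $\iota(x)=-x$, or $B=\Sbb^3\subset\R\times\R^3$ with $\iota(x_0,x)=(x_0,-x)$. The quotient of $\Sbb^1\times B$ by $(\theta,p)\mapsto(-\theta,\iota p)$ has $16$, respectively $4$, singular points modelled on $\R^4/\pm1$. Replace their neighbourhoods by disc bundles over $\Sbb^2$ of Euler number $-2$.

For $B=\Tbb^3$ this is the K3 surface. For $B=\Sbb^3$ the orbifold is the quotient of $\R\times\Sbb^3$ by a group generated by two involutions with fixed points. Hence its underlying space and its resolution are simply connected. As $b_2(\Sbb^1\times\Sbb^3)=0$, the four spheres span the rational second homology. The intersection form is thus negative definite of rank four, and reversing the orientation gives $M_4$.

Remove from $B$ two disjoint balls interchanged by $\iota$. This removes one copy of $\Sbb^1\times\Dbb^3$ from the quotient, and it suffices to show that the rest of the resolution is thin. Take adapted metrics $b+\lambda^2f^2\d\theta^2$ with $b$ and $f$ invariant under $\iota$, and with $b$ flat and $f=1$ near the fixed points. They descend to orbifold metrics of uniformly bounded curvature and volume $O(\lambda)$ which are flat near the singular points.

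For each $\lambda$, fix a small flat annulus around each singular point, and interpolate there to a rescaled Eguchi--Hanson metric. The latter is Ricci-flat and converges smoothly to the flat metric on the annulus as its scale tends to zero. So we can achieve $|\Ric|\le1$ on the modified region, with an arbitrarily small change of volume.
\end{proof}

\section{Blocks of positive volume}\label{sec_positive}
\subsection{Locally symmetric cusps}
\begin{prop}\label{prop_cusp}
Scale each of the real or complex hyperbolic manifolds of Theorem \ref{thm_known} so that $\Ric=-g$. Then it is the interior of an almost Einstein block with volume $\Vol(g)>0$. In the real case the boundary actions are linear. In the complex case they rotate the normal circles of the four removed curves.
\end{prop}
\begin{proof}
In each cusp the metric is $\d t^2+e^{-2\alpha t}h+c^2e^{-2\beta t}\eta^2$, where $h$ is a flat metric on a torus and $\alpha>0$. In the real case we choose any circle subgroup of the cusp section, and then $\beta=\alpha$ and $\d\eta=0$. In the complex case the circle comes from the centre of the Heisenberg group, $\beta=2\alpha$, and $\d\eta$ is a constant multiple of the area form of $h$.

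Fix positive functions $a,f$ with $(a,f)=(e^{-\alpha s},e^{-\beta s})$ for $s\le0$ and $(a,f)=(1,e^{-s})$ for $s\ge1$. With $s=t-T$, replace the metric in the cusp by the adapted metric
\[
\d s^2+e^{-2\alpha T}a(s)^2h+c^2e^{-2\beta T}f(s)^2\eta^2 .
\]
By the dilations of $\R^{n-1}$, respectively of the Heisenberg group, its local geometry on $\{s\ge0\}$ does not depend on $T$. Its curvature is bounded by Remark \ref{bem_block}, and the volume of $\{s\ge0\}$ tends to zero as $T\to\infty$.
\end{proof}

\begin{kor}\label{kor_spheres}
Every closed three-manifold, and every standard sphere $\Sbb^n$ with $n\ge3$, is decomposable with positive volume.
\end{kor}
\begin{proof}
For three-manifolds and for $\Sbb^4$, combine Theorem \ref{thm_known}, Proposition \ref{prop_cusp} and Corollary \ref{kor_dehn}.

Let $n\ge5$. By induction, $\Sbb^{n-2}$ has metrics satisfying \eqref{eq_AE} with $v>0$. Let $P$ be the two-sphere with three open discs removed. Taking products with the complete metric of curvature $-1$ and area $2\pi$ on the interior of $P$, we see that $\Sbb^{n-2}\times P$ is almost Einstein with volume $2\pi v$. Attach two copies of $\Sbb^{n-2}\times\Dbb^2$ and one of $\Dbb^{n-1}\times\Sbb^1$. These are thin by Lemma \ref{lem_thin}, and the result is $\partial(\Dbb^{n-1}\times\Dbb^2)=\Sbb^n$.
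\end{proof}

\subsection{Divisors with normal crossings}
Let $(X,D)$ be as in Theorem \ref{thm_KE}, and let $D_j$ be the components of $D$. At every node fix holomorphic coordinates with $D=\{z_1z_2=0\}$. Let $D_j^\circ$ be $D_j$ without the nodes, and let $Y_j\to D_j^\circ$ be the circle bundle of normal directions. Near a node at which $D_j=\{z_1=0\}$, the manifold $Y_j$ has a radial coordinate $|z_2|$ and two angles $\theta_1,\theta_2$.

\begin{defi}
A \emph{pairing} consists of an involution $j\mapsto j'$ without fixed points and of equivariant diffeomorphisms $\varphi_j\colon Y_j\to Y_{j'}$ with $\varphi_{j'}=\varphi_j^{-1}$. Near each puncture of $D_j^\circ$, we require $\varphi_j$ to preserve the radial coordinate and to act on the two angles by a fixed affine map of $\Tbb^2$.
\end{defi}

Using polar coordinates, attach the $Y_j$ to $X\setminus D$ as boundary faces, and glue the faces by the $\varphi_j$. We call the resulting open four-manifold $Z$. Each node, together with its two adjacent faces, contributes a set
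\[
\big((t_0,\infty]^2\setminus\{(\infty,\infty)\}\big)\times\Tbb^2
\]
with coordinates $(t_1,t_2,\theta_1,\theta_2)$. The pairing joins these sets into cycles, and the cycles are the ends of $Z$. Each end is the product of a ray and an affine $\Tbb^2$-bundle over a circle. The linear part of the monodromy of this bundle is called the monodromy of the end.

\begin{prop}\label{prop_pairing}
Suppose that every end of $Z$ has unipotent monodromy. On each end let the circle act by fibre translations in a direction fixed by the monodromy. Then $Z$ is the interior of an almost Einstein block with volume $\Vol(g_{KE})>0$.
\end{prop}
\begin{proof}
\emph{Step 1: A symmetric model near $D$.}
Choose a Hermitian metric on $X$ which is Euclidean in the coordinates at the nodes. Its Fermi coordinates give, near $D_j$, a projection to $D_j$, a distance $r_j$ and a connection form $\eta_j$. Put $t_j=\log\log\frac1{r_j}$. Choose metrics $h_j$ on $D_j^\circ$ which equal the Poincar\'e metric of the given coordinate near each puncture. The metrics
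\[
g_0=\d t_j^2+e^{-2t_j}\eta_j^2+h_j
\]
agree with the local model near the nodes. They therefore define one metric on a punctured neighbourhood of $D$.

We check that $g_0$ has Poincar\'e type. In a holomorphic chart $(z,w)$ with $D=\{z=0\}$, the Fermi coordinates are $\tilde z=u(w)z+O(|z|^2)$ and $\tilde w=w+O(|z|)$, with $u$ smooth and nowhere zero. Thus $\log(\tilde z/z)$ and $\tilde w$ are smooth in $(|z|,\theta,w)$ up to $|z|=0$, where they depend only on $w$. The unit vector fields of the Poincar\'e metric are $|z|\log|z|\,\partial_{|z|}$ and $\log|z|\,\partial_\theta$. Any iterated derivative of the two functions which involves one of these fields is $O(|z|\,|\log|z||^m)$ for some $m$. Hence $\d t_j-\d t$, $e^{-t_j}\eta_j-e^{-t}\d\theta$ and $\d\tilde w-\d w$ tend to zero with all derivatives as $z\to0$, as required.

\emph{Step 2: Cutting off.}
Let $T$ be large and $\lambda=e^{-T}$. Fix a cut-off function $\rho$ equal to $1$ on $(-\infty,-5]$ and to $0$ on $[-4,\infty)$. Put $\psi=\prod_j\rho(t_j-T)$, where each factor is extended by $1$ away from $D_j$. By Theorem \ref{thm_KE} and Step 1, the metric $\psi g_{KE}+(1-\psi)g_0$ has curvature bounded independently of $T$. It equals $g_{KE}$ outside a set of volume $O(\lambda)$, and it equals $g_0$ wherever some $t_j\ge T-4$.

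\emph{Step 3: Gluing the faces.}
Keep the points at which all $t_j<T+1$ and at most one $t_j\ge T-2$. In this set the collars $\{|t_j-T|<1\}$ are disjoint. Write $s=t_j-T$ and identify the collars in pairs by $(s,y)\mapsto(-s,\varphi_j(y))$. Up to a reparametrization of the $t_j$ in the range $t_j>T-2$, the result is $Z$ with product neighbourhoods of its ends removed. On each collar we have two metrics,
\[
\d s^2+h_j+\lambda^2e^{-2s}\eta_j^2\qquad\text{and}\qquad\d s^2+\varphi_j^*h_{j'}+\lambda^2e^{2s}(\varphi_j^*\eta_{j'})^2,
\]
and we pass from the first to the second with a fixed cut-off function of $s$.

Over a fixed compact part of $D_j^\circ$, the curvature of the glued metric is uniformly bounded by Lemma \ref{lem_shrink}. Near a puncture we have
\[
h_j=\varphi_j^*h_{j'}=\d t^2+e^{-2t}\d\theta_2^2,\qquad\eta_j=\d\theta_1,\qquad\varphi_j^*\eta_{j'}=\pm(\d\theta_1+m\,\d\theta_2),
\]
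with a fixed integer $m$ and with $t<T$. Around a level $t=t_*$ use the coordinates $u=t-t_*$, $y_1=\lambda\theta_1$, $y_2=e^{-t_*}\theta_2$. The two metrics are then the sum of $\d s^2+\d u^2+e^{-2u}\d y_2^2$ and of
\[
e^{-2s}\d y_1^2,\qquad\text{respectively}\qquad e^{2s}(\d y_1+me^{t_*-T}\d y_2)^2 .
\]
Since $e^{t_*-T}\in[0,1]$, these lie in a compact family of metrics. So the curvature is uniformly bounded here as well. The collars have volume $O(\lambda)$.

\emph{Step 4: The ends.}
Consider the part of the glued manifold where two of the $t_j$ exceed $T-3$. It is a union of affine $\Tbb^2$-bundles over annuli, one for each end of $Z$. In the coordinates $s_l=t_l-T$ at a node,
\[
g_0=\d s_1^2+\d s_2^2+\lambda^2\big(e^{-2s_1}\d\theta_1^2+e^{-2s_2}\d\theta_2^2\big),
\]
and neither the gluing maps nor the cut-off functions depend on $T$. Hence these bundles are independent of $T$. The metric on them is $b+\lambda^2q$ as in Lemma \ref{lem_shrink}, with $b$ and $q$ independent of $T$.

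Cut along the bundle $L$ over a fixed core circle of each annulus, discard the outer part, and attach $[0,\infty)\times L$. Since $L$ has a section and unipotent monodromy, it is the mapping torus of $(\vartheta_1,\vartheta_2)\mapsto(\vartheta_1+\ell\vartheta_2,\vartheta_2)$ for some $\ell\in\Z$, with the circle acting on $\vartheta_1$. If $\sigma\in[0,1]$ is the base coordinate, then $\eta=\d\vartheta_1+\ell\sigma\,\d\vartheta_2$ is a connection form on $L$. Extend $b$ and $q$, independently of $T$, so that for $t\ge1$
\[
b+\lambda^2q=\d t^2+(\d\sigma^2+\lambda^2\d\vartheta_2^2)+\lambda^2e^{-2t}\eta^2 .
\]
This has the form \eqref{eq_end}. Its curvature is bounded, and it is independent of $\lambda$, as one sees by rescaling $\vartheta_1$ and $\vartheta_2$. On the compact transition region Lemma \ref{lem_shrink} applies. The attached ends have volume $O(\lambda^2)$.

The block obtained in this way is, up to diffeomorphism, independent of $T$. Letting $T\to\infty$ proves the claim.
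\end{proof}

\section{Three definite four-manifolds}\label{sec_definite}
\begin{prop}\label{prop_definite}
For $k=1,2,3$ there is a manifold $M_k$, homeomorphic to $k\CP^2$, which is decomposable with positive volume.
\end{prop}

The three manifolds come from the same kind of configuration.

\begin{lem}\label{lem_config}
For $k=1,2,3$ there are an oriented four-manifold $W$, a point $o\in W$ and tori $T_0,\dots,T_k\subset W$ with the following properties.
\begin{enumerate}
\item[\emph{(i)}] $W$ is the complement of finitely many fibres, possibly none, in a $\Tbb^2$-bundle over $\Tbb^2$ of signature zero.
\item[\emph{(ii)}] The $T_i$ have trivial normal bundles and meet only at $o$, near which they are pairwise transverse complex curves. Their strict transforms $\widetilde T_i$ in the blow-up $\widetilde W$ at $o$ are thus disjoint tori of self-intersection $-1$.
\item[\emph{(iii)}] $\widetilde W\setminus\bigcup_i\widetilde T_i$ is the interior of an almost Einstein block with positive volume. The boundary action rotates the normal circles of the $\widetilde T_i$, and it is linear on the three-tori around the missing fibres.
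\item[\emph{(iv)}] $\pi_1(W)$ is normally generated by one primitive loop on each $T_i$ together with one primitive loop on the three-torus around each missing fibre.
\end{enumerate}
\end{lem}
\begin{proof}
For $k=3$ take $W=E\times E$ and the four curves of Theorem \ref{thm_known} (iii). They meet only at the origin, because $\zeta$ and $1-\zeta$ are units. Property (iii) is Proposition \ref{prop_cusp}. The curves contain the loops $(1,0)$, $(0,1)$, $(\zeta,\zeta)$ and $(1,\zeta)$, respectively, and these generate $\pi_1(W)=\Z[\zeta]^2$. From now on let $k\in\{1,2\}$.

\emph{Step 1: The pair $(X,D)$.}
Put $u_0=(1,0)$, $u_1=(0,1)$, $u_2=(1,1)$. Let $S\supset(\C^*)^2$ be the smooth toric surface whose fan has the rays $\pm u_0,\dots,\pm u_k$. Its boundary divisors $D_i^\pm$ form a square of curves of self-intersection $0$ if $k=1$, and a hexagon of curves of self-intersection $-1$ if $k=2$.

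For each $i$, choose a basis $z,w$ of the characters of $(\C^*)^2$ such that the one-parameter subgroup of $u_i$ is $\{w=1\}$, parametrized by $z$. Away from the nodes, $D_i^+=\{z=0\}$ and $D_i^-=\{z=\infty\}$, and $w\in\C^*$ is a coordinate on both. The closure $C_i$ of $\{w=1\}$ is a fibre of $w\colon S\to\CP^1$, and hence a rational curve of self-intersection zero. Any two of the $u_i$ form a basis of $\Z^2$. So the $C_i$ meet only at $o=(1,1)$, and they do so transversally.

Blow up $o$. The strict transforms $\widetilde C_i$ are disjoint $(-1)$-curves, and we contract them. Call the resulting surface $X$, and let $D$ be the image of $\bigcup_iD_i^\pm$. The curve $\widetilde C_i$ becomes a new node $D_i^+\cap D_i^-$, with local coordinates
\begin{align}\label{eq_xi}
\xi_1=\frac{z(w-1)}{z-1},\quad\xi_2=\frac{w-1}{z-1},\qquad\text{that is,}\qquad z=\frac{\xi_1}{\xi_2},\quad w-1=\xi_1-\xi_2 .
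\end{align}
At the old nodes we use the toric coordinates.

For $k=1$, $X$ is rational with Picard number one, so $X=\CP^2$. The divisor $D$ consists of four lines in general position, and $K_X+D=\mathcal O(1)$. For $k=2$, $X$ has Picard number two and $D$ consists of six rational curves of self-intersection zero. Their dual graph is a hexagon with its three long diagonals. Hence $X=\CP^1\times\CP^1$, $D$ consists of three fibres of each ruling, and $K_X+D=\mathcal O(1,1)$. In both cases $K_X+D$ is ample.

\emph{Step 2: The pairing.}
The faces over $D_i^+$ and $D_i^-$ both have the coordinates $(\arg z,w)$ with $w\in\C\setminus\{0,1\}$. We glue them by
\begin{align}\label{eq_phi}
\varphi_i(\arg z,w)=(\arg z+\beta_i(w),w).
\end{align}
Here $\beta_i=0$, unless $k=1$ and $i=0$. In that case $\beta_0\colon\C^*\to\R/2\pi\Z$ is a smooth map which equals $\arg w$ outside a small disc around $1$ and vanishes near $1$.

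At the old nodes the radial coordinate is $|w|^{\pm1}$, and \eqref{eq_phi} is linear in the angles. At a new node put $\theta_l=\arg\xi_l$. By \eqref{eq_xi} we have $\arg z=\theta_1-\theta_2$, while $w-1=-\xi_2$ on $D_i^+$ and $w-1=\xi_1$ on $D_i^-$. So $\varphi_i$ preserves the radial coordinate $|w-1|$ and acts on the angles by
\begin{align}\label{eq_mono}
(\theta_1,\theta_2)\mapsto(\theta_2+\pi,\ 2\theta_2-\theta_1+\pi).
\end{align}
Thus \eqref{eq_phi} defines a pairing.

\emph{Step 3: The manifold $W$.}
Write $(\C^*)^2=\R^2\times\Tbb^2$. Attaching the faces over all $w\in\C^*$, now including $w=1$, gives $Q\times\Tbb^2$, where $Q$ is a square or a hexagon without its vertices. Let $W$ be the result of gluing these faces by \eqref{eq_phi}. Opposite sides of $Q$ are identified by translation, so $W$ is a $\Tbb^2$-bundle over a torus with $k$ punctures.

For $k=2$ the bundle is trivial. For $k=1$ its monodromies across the two pairs of sides are a Dehn twist and the identity. In both cases the monodromy around each puncture is trivial. The bundle therefore extends over the closed torus, as the product of a circle and a three-manifold. This gives (i). The cylinders $\{w=1\}$ close up to tori $T_i$, whose normal bundles are trivialized by $w-1$. This gives (ii).

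By construction, $X\setminus D$ is the blow-up of $(\C^*)^2$ at $o$ without the $\widetilde C_i$. Hence the manifold $Z$ of the pairing is $\widetilde W\setminus\bigcup_i\widetilde T_i$. The old nodes form the $k$ ends over the punctures, which have trivial monodromy. Each new node forms by itself the end around $\widetilde T_i$. Its monodromy is the linear part of \eqref{eq_mono}, which is unipotent and fixes $(1,1)$. The corresponding action $(\xi_1,\xi_2)\mapsto e^{i\theta}(\xi_1,\xi_2)$ fixes $z$ and rotates the normal planes of $\widetilde T_i$. Now (iii) follows from Proposition \ref{prop_pairing}.

Finally, the ray $\{z>0,\ w=1\}$ closes up to a primitive loop $a_i\subset T_i$ through $o$. Its projection crosses the $i$-th pair of sides of $Q$ once and meets no other side. These projections freely generate the fundamental group of the punctured torus. Hence the quotient of $\pi_1(W)$ by the normal closure of $a_0,\dots,a_k$ is the group of coinvariants of the fibre group $\Z^2$ under the monodromy. It is $\Z$ for $k=1$ and $\Z^2$ for $k=2$. It is thus generated by $k$ primitive fibre loops, and we place one of them at each of the $k$ missing fibres. This proves (iv).
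\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_definite}]
Let $U_i$ be the normal disc bundle of $\widetilde T_i$, with the circle rotating its fibres. Let the circle act on $\CP^2$ as in the proof of Proposition \ref{prop_sum}. Form $U_i\#\CP^2$ equivariantly, at a point of $\widetilde T_i$ and a point of the fixed line. The fixed set consists of one point and a torus $T_i'$ of self-intersection $-1+1=0$, and the action is free elsewhere. By Lemma \ref{lem_thin} (iii), the complement in $U_i\#\CP^2$ of an invariant neighbourhood $\Tbb^2\times\Dbb^2$ of $T_i'$ is thin.

Glue these $k+1$ thin blocks to the block of Lemma \ref{lem_config} (iii). We obtain an almost Einstein block $N$ with positive volume, whose boundary consists of three-tori with linear actions. Its interior is
\[
\big(W\#\CPb^2\#(k+1)\CP^2\big)\setminus\bigcup_iT_i' .
\]
A line through the isolated fixed point of the $i$-th copy of $\CP^2$, chosen away from the connected sum region, meets $T_i'$ transversally once and misses the other tori. So the meridians of the $T_i'$ are null-homotopic in $N$, and $\pi_1(N)=\pi_1(W)$. Push the loops of Lemma \ref{lem_config} (iv) to $\partial N$ and perform the Dehn fillings that kill them. The resulting closed manifold $M_k$ is simply connected. By Corollary \ref{kor_dehn} it is decomposable with positive volume.

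Removing and regluing copies of $\Tbb^2\times\Dbb^2$ changes neither $\chi$ nor, by Novikov additivity, $\tau$. By Lemma \ref{lem_config} (i),
\[
\chi(M_k)=1+(k+1)=k+2,\qquad\tau(M_k)=-1+(k+1)=k .
\]
The intersection form is therefore positive definite of rank $k$, and $M_k$ is homeomorphic to $k\CP^2$.
\end{proof}

\section{The Hitchin--Thorpe threshold}\label{sec_main}
We call a four-manifold \emph{standard} if it is diffeomorphic to $\Sbb^4$ or to a connected sum of copies of $\CP^2$, $\Sbb^2\times\Sbb^2$ and the K3 surface, each with either orientation.

\begin{thm}\label{thm_main}
Let $M$ be a closed, simply connected four-manifold. The following are equivalent:
\begin{enumerate}
\item[\emph{(i)}] $2\chi(M)>3|\tau(M)|$.
\item[\emph{(ii)}] $M$ is homeomorphic to a manifold $M'$ which is decomposable with positive volume.
\item[\emph{(iii)}] $M$ is homeomorphic to a manifold $M'$ carrying metrics $g_j$ with uniformly bounded Ricci curvature such that
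\[
\Vol(g_j)\to v>0\qquad\text{and}\qquad\Vol\{\Ric_{g_j}\ne-g_j\}\to0 .
\]
\end{enumerate}
If $2\chi=3|\tau|$, then \emph{(ii)} and \emph{(iii)} hold with volume $v=0$. One can take $M'$ standard if $M$ is spin, if $\tau=0$, and for all but finitely many of the remaining homeomorphism types.
\end{thm}
\begin{proof}
Lemma \ref{lem_glue} shows that (ii) implies (iii). Under (iii) we have $\int\scal^2\to16v$ and $\int|\Rico|^2\to0$, so (i) follows from \eqref{eq_HT}.

Now assume $2\chi\ge3|\tau|$. Orient $M$ so that $\tau\ge0$, and put $a=b^-(M)$. Then $\chi=2+2a+\tau$ and
\begin{align}\label{eq_count}
2\chi-3\tau=4(a+1)-\tau .
\end{align}
In particular, the intersection form is indefinite or has rank at most four. It suffices to find a simply connected, decomposable $M'$ with the same $a$, $\tau$ and parity.

Put $M_0=\Sbb^4$. By Corollary \ref{kor_spheres} and Proposition \ref{prop_definite}, the manifolds $M_0,M_1,M_2,M_3$ are decomposable with positive volume. By Proposition \ref{prop_kummer}, $M_4$ and the K3 surface are decomposable with volume $0$. We combine them using Proposition \ref{prop_sum}.

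\emph{Odd form, $\tau>0$.} By \eqref{eq_count} we can write $\tau=k_0+\dots+k_a$ with $0\le k_i\le4$. Take
\[
M'=M_{k_0}*\dots*M_{k_a}=M_{k_0}\#\cdots\#M_{k_a}\#\,a(\Sbb^2\times\Sbb^2).
\]
Its form is odd, as some $k_i>0$. Its volume is positive exactly when some $k_i\le3$, that is, when $2\chi>3\tau$.

\emph{Odd form, $\tau=0$.} Take $M'=\Sbb^4\#\,a(\CP^2\#\CPb^2)$, which has positive volume.

\emph{Even form.} Here $\tau=16m$, and $l=a+1-4m\ge0$ by \eqref{eq_count}. Let $M'$ be the $*$-sum of $l$ copies of $\Sbb^4$ and $m$ copies of the K3 surface with reversed orientation. It is spin, has signature $16m$, and
\[
b^-(M')=3m+(m+l-1)=a .
\]
Its volume is positive exactly when $l>0$, that is, when $2\chi>3\tau$.

In the last two cases $M'$ is standard. For the first case, Wall's theorem gives an $a_0$ such that $M_k\#a_0(\Sbb^2\times\Sbb^2)$ is diffeomorphic to $k\CP^2\#a_0(\Sbb^2\times\Sbb^2)$ for $k=1,\dots,4$. If $a\ge a_0$, we can replace the summands $M_{k_i}$ one after another, so $M'$ is standard. By \eqref{eq_count}, only finitely many homeomorphism types have $a<a_0$.
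\end{proof}

The Gauss--Bonnet formula can be written as $\int|\Rm|^2=32\pi^2\chi+4\int|\Rico|^2$, with the tensor norm of $\Rm$. Together with \eqref{eq_HT}, Theorem \ref{thm_main} determines when the resulting bound for the total curvature is sharp.

\begin{kor}
A closed, simply connected four-manifold satisfies $2\chi\ge3|\tau|$ if and only if it is homeomorphic to a manifold on which
\[
\inf_g\int|\Rico|^2=0,\qquad\text{or equivalently}\qquad\inf_g\int|\Rm|^2=32\pi^2\chi .
\]
\end{kor}

We can now answer the question of De\,Lellis--Topping.

\begin{thm}\label{thm_schur}\leavevmode
\begin{enumerate}
\item[\emph{(i)}] Let $M$ be a closed three-manifold, a sphere $\Sbb^n$ with $n\ge3$, or any other manifold that is decomposable with positive volume. Then $M$ carries metrics $g_j$ with uniformly bounded Ricci curvature and volume such that, for all $1\le p<\infty$,
\[
\lim_{j\to\infty}\int_M|\Rico|^p=0\qquad\text{and}\qquad\lim_{j\to\infty}\int_M|\scal-\overline{\scal}|^p>0 .
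\]
In particular, \eqref{eq_AS} fails on $M$ for every $C$.
\item[\emph{(ii)}] Let $M$ be a closed, simply connected four-manifold. There is a constant $C$ such that \eqref{eq_AS} holds for all metrics on all manifolds homeomorphic to $M$ if and only if $2\chi(M)\le3|\tau(M)|$. In this case the optimal constant is $12$.
\end{enumerate}
\end{thm}
\begin{proof}
(i) By Corollary \ref{kor_spheres}, in all cases $M$ is decomposable with some volume $v>0$. By Lemmas \ref{lem_drill} (i) and \ref{lem_glue}, it arises from an almost Einstein block by a single gluing along a torus $\Tbb^{n-1}$ with a linear action.

In the proof of Lemma \ref{lem_glue}, let the path $h_s$ pass through a flat metric and rest there on some interval, on which we also take $\eta=\d\theta$. The neck \eqref{eq_neck} then contains a flat product cylinder. After $\lambda$ has been chosen, we lengthen this cylinder until its volume is $v$. This changes neither the manifold nor the curvature bound.

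We obtain metrics $g_j$ with uniformly bounded Ricci curvature. They satisfy $\Ric=-g_j$ on a set of volume $v+o(1)$ and $\Ric=0$ on a set of volume $v$, and the rest of $M$ has volume $o(1)$. Hence $\overline{\scal}\to-\frac n2$, and
\[
\int_M|\Rico|^p\to0,\qquad\int_M|\scal-\overline{\scal}|^p\to2v\Big(\frac n2\Big)^p .
\]

(ii) If $2\chi>3|\tau|$, then no constant exists, by (i) and Theorem \ref{thm_main}. If $2\chi\le3|\tau|$, then \eqref{eq_HT} gives
\[
\int_M(\scal-\overline{\scal})^2\le\int_M\scal^2\le12\int_M|\Rico|^2 .
\]
To see that $12$ is optimal, fix a metric $g$. Take functions $u_j\ge1$ which are bounded in $C^1$ and have $\|\Delta u_j\|_{L^2}\to\infty$. The scalar curvature of $u_j^2g$ is $u_j^{-3}(\scal_gu_j-6\Delta u_j)$. Along this sequence $\int\scal^2\to\infty$, while $\overline{\scal}{}^2\Vol$ stays bounded, by an integration by parts. Moreover $\int\scal^2-12\int|\Rico|^2$ is conformally invariant by \eqref{eq_GB}. So the quotient of the two integrals in \eqref{eq_AS} tends to $12$.
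\end{proof}

\section{Comments}\label{sec_comments}
The passage to a homeomorphic manifold in Theorems \ref{thm_main} and \ref{thm_schur} cannot be avoided. In fact, the almost-Schur inequality distinguishes smooth structures.

\begin{prop}\label{prop_exotic}
Let $M$ be a smooth quintic surface in $\CP^3$ blown up at two points. Then \eqref{eq_AS} holds with $C=120$ for every metric on $M$, but it fails for every $C$ on a manifold homeomorphic to $M$.
\end{prop}
\begin{proof}
The quintic is simply connected with $c_1^2=5$, and $M$ has $\chi=57$ and $\tau=-37$. Thus $2\chi-3|\tau|=3$, and the second claim follows from Theorems \ref{thm_main} and \ref{thm_schur} (i). By \cite[Section 3]{lebrun1}, every metric on a blow-up of a minimal surface $X$ of general type satisfies
\[
\frac1{4\pi^2}\int2|W^+|^2+\frac{\scal^2}{24}\ge\frac23c_1^2(X).
\]
On $M$, \eqref{eq_GB} therefore gives $\int|\Rico|^2\ge8\pi^2(\frac{10}3-3)=\frac{8\pi^2}3$. Then \eqref{eq_HT} yields $\int\scal^2\le12\int|\Rico|^2+288\pi^2\le120\int|\Rico|^2$.
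\end{proof}

The positive half of Theorem \ref{thm_schur} (ii) holds for all closed, oriented four-manifolds. Counterexamples exist with any finitely presented fundamental group $G$. To see this, represent the relators of $G$ by a link in a connected sum $B$ of copies of $\Sbb^1\times\Sbb^2$. In $\Sbb^1\times B$, each component is surrounded by a shell $[0,1]\times\Tbb^3$. By Lemma \ref{lem_thin} (ii) we may let the circle act on this shell along a longitude of the component. Replace a neighbourhood of one orbit in each shell, and of one orbit $\Sbb^1\times\{p\}$ outside the shells, by $\Sbb^2\times\Dbb^2$. The result is decomposable and has fundamental group $G$, and its $*$-sum with $\Sbb^4$ has positive volume. We do not classify the four-manifolds with non-trivial fundamental group on which \eqref{eq_AS} holds.

On $\Sbb^3$ and $\Sbb^4$ our counterexamples are hyperbolic or flat outside a set of small volume. These are the metrics induced on the intersections of the Minkowski lightcone with timelike and null affine hyperplanes. Off that small set, the examples are thus locally isometric to sections of the lightcone of constant spacetime mean curvature, with two different values of the constant. They are not constructed within one conformal class, so they do not decide the question raised in \cite{wolff} about closed cross sections.

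Finally, we do not claim that the metrics of Theorem \ref{thm_main} can be deformed to Einstein metrics, and we have not determined whether $M_1$, $M_2$, $M_3$ are standard. The theorem does restrict any further topological obstruction to Einstein metrics on simply connected four-manifolds. No such obstruction can persist under errors in the Einstein equation that are bounded and supported on sets of small volume.

\begin{thebibliography}{99}
\bibitem{anderson1} M.~T. Anderson. Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem. \emph{Duke Math. J.} 68 (1992).
\bibitem{anderson2} M.~T. Anderson. Dehn filling and Einstein metrics in higher dimensions. \emph{J. Differential Geom.} 73 (2006).
\bibitem{besse} A.~L. Besse. \emph{Einstein Manifolds}. Springer, 1987.
\bibitem{CG} J. Cheeger and M. Gromov. Collapsing Riemannian manifolds while keeping their curvature bounded I. \emph{J. Differential Geom.} 23 (1986).
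\bibitem{cheng} X. Cheng. A generalization of almost-Schur lemma for closed Riemannian manifolds. \emph{Ann. Global Anal. Geom.} 43 (2013).
\bibitem{chustern} A.~C.-P. Chu and D. Stern. A variational construction for Einstein metrics on connected sums of $S^2\times S^2$. arXiv:2610.29882.
\bibitem{DM} C. De\,Lellis and S. M\"uller. Optimal rigidity estimates for nearly umbilical surfaces. \emph{J. Differential Geom.} 69 (2005).
\bibitem{DT} C. De\,Lellis and P.~M. Topping. Almost-Schur lemma. \emph{Calc. Var. Partial Differential Equations} 43 (2012).
\bibitem{DS} L.~F. Di\,Cerbo and M. Stover. Classification and arithmeticity of toroidal compactifications with $3\bar c_2=\bar c_1^2=3$. \emph{Geom. Topol.} 22 (2018).
\bibitem{FPS} R. Fintushel, B.~D. Park and R.~J. Stern. Reverse engineering small 4-manifolds. \emph{Algebr. Geom. Topol.} 7 (2007).
\bibitem{foscolo} L. Foscolo. ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface. \emph{J. Differential Geom.} 112 (2019).
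\bibitem{freedman} M.~H. Freedman. The topology of four-dimensional manifolds. \emph{J. Differential Geom.} 17 (1982).
\bibitem{GW1} Y. Ge and G. Wang. An almost Schur theorem on 4-dimensional manifolds. \emph{Proc. Amer. Math. Soc.} 140 (2012).
\bibitem{GW2} Y. Ge and G. Wang. A new conformal invariant on 3-dimensional manifolds. \emph{Adv. Math.} 249 (2013).
\bibitem{GM} M. Golla and B. Martelli. Pair of pants decomposition of 4-manifolds. \emph{Algebr. Geom. Topol.} 17 (2017).
\bibitem{GS} R.~E. Gompf and A.~I. Stipsicz. \emph{4-Manifolds and Kirby Calculus}. Amer. Math. Soc., 1999.
\bibitem{HSVZ} H.-J. Hein, S. Sun, J. Viaclovsky and R. Zhang. Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface. \emph{J. Amer. Math. Soc.} 35 (2022).
\bibitem{hirzebruch} F. Hirzebruch. Chern numbers of algebraic surfaces: an example. \emph{Math. Ann.} 266 (1984).
\bibitem{hitchin} N. Hitchin. Compact four-dimensional Einstein manifolds. \emph{J. Differential Geom.} 9 (1974).
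\bibitem{iv1} D. Ivan\v si\'c. Hyperbolic structure on a complement of tori in the 4-sphere. \emph{Adv. Geom.} 4 (2004).
\bibitem{iv2} D. Ivan\v si\'c. A topological 4-sphere that is standard. \emph{Adv. Geom.} 12 (2012).
\bibitem{kobayashi} R. Kobayashi. K\"ahler--Einstein metric on an open algebraic manifold. \emph{Osaka J. Math.} 21 (1984).
\bibitem{KP} T. K\"onig and J.~W. Peteranderl. An almost-almost-Schur lemma on the 3-sphere. arXiv:2510.25723.
\bibitem{lebrun1} C. LeBrun. Ricci curvature, minimal volumes, and Seiberg--Witten theory. \emph{Invent. Math.} 145 (2001).
\bibitem{lebrun2} C. LeBrun. Curvature functionals, optimal metrics, and the differential topology of 4-manifolds. In \emph{Different Faces of Geometry}, Kluwer/Plenum, 2004.
\bibitem{martelli} B. Martelli. Five tori in $S^4$. arXiv:2401.03460.
\bibitem{mikhalkin} G. Mikhalkin. Decomposition into pairs-of-pants for complex algebraic hypersurfaces. \emph{Topology} 43 (2004).
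\bibitem{myers} R. Myers. Excellent 1-manifolds in compact 3-manifolds. \emph{Topology Appl.} 49 (1993).
\bibitem{thorpe} J.~A. Thorpe. Some remarks on the Gauss--Bonnet integral. \emph{J. Math. Mech.} 18 (1969).
\bibitem{TY} G. Tian and S.-T. Yau. Existence of K\"ahler--Einstein metrics on complete K\"ahler manifolds and their applications to algebraic geometry. In \emph{Mathematical Aspects of String Theory}, World Scientific, 1987.
\bibitem{wall} C.~T.~C. Wall. On simply-connected 4-manifolds. \emph{J. London Math. Soc.} 39 (1964).
\bibitem{wolff} M. Wolff. A De\,Lellis--M\"uller type estimate on the Minkowski lightcone. arXiv preprint, June 2023.
\end{thebibliography}
\end{document}
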